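\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\CP{\mathbb{C}P}
\def\Ac{\mathcal{A}}
\def\Bc{\mathcal{B}}
\def\Fc{\mathcal{F}}
\def\Mc{\mathcal{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mod}{mod}

\title[Products of Mandelbrot sets]{Products of Mandelbrot sets in spaces of rational functions of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a tuning theorem for rational functions of arbitrary degree.
Primitive superattracting cycles of period at least three can be replaced,
independently and uniquely, with arbitrary connected quadratic Julia sets,
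unless the function has a renormalization of one special kind.
The resulting functions form a homeomorphic copy of a power of the Mandelbrot set.
\end{abstract}

\maketitle

\section{Introduction}
Let $R:\CP^1\to\CP^1$ be a hyperbolic critically finite rational function of degree $d\ge 2$,
and $P$ the union of its critical orbits, critical points included.
Fix a union $I\subseteq P$ of $m\ge1$ cycles.
We assume that each of them contains exactly one critical point, that this point is simple,
and that no point of $Z=P-I$ is mapped to $I$.
The set $I$ is called {\em primitive} if the Fatou components $U_x\ni x$, $x\in I$, are
Jordan domains with disjoint closures.
A {\em tuning} of $R$ is a rational function in which the closed disks $\overline U_x$ are replaced
with connected quadratic-like filled Julia sets, the rest of the combinatorics being unchanged.
Straightening these sets gives a map $\chi$ from the space $\Mc(R,I)$ of tunings
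to the $m$-th power of the Mandelbrot set $M$.

\begin{Mthm}
Suppose that $I$ is primitive, that its cycles have periods at least three,
and that the pair $(R,I)$ is not exceptional.
Then $\Mc(R,I)$ is compact, and
$$
\chi:\Mc(R,I)\to M^m
$$
is a homeomorphism.
The quadratic-like restrictions of all tunings can be chosen with moduli bounded away from zero.
\end{Mthm}

Precise definitions are in Section \ref{s:tun}.
Briefly, $(R,I)$ is {\em exceptional} if some invariant multicurve cuts out a periodic piece
whose return map is not a polynomial and has a point of $I$ as a periodic point of period one or two.
Functions without invariant multicurves are thus never exceptional, and we obtain

\begin{cor}
\label{C:carpet}
Let $R$ have $2d-2$ superattracting cycles, all of period at least three.
If the Julia set of $R$ is a Sierpi\'nski carpet, and $R$ has no completely invariant multicurve,
then the tunings of $R$ form a homeomorphic copy of $M^{2d-2}$ in the
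moduli space of degree $d$ functions with marked critical points.
\end{cor}

When the inserted Julia sets are locally connected, a tuning is related to $R$ by a
partially defined semiconjugacy, holomorphic on the basin of $Z$ (Theorem \ref{T:semi}).
Timorin \cite{T} constructs partial semiconjugacies whose target is critically finite and hyperbolic.
Here the target may have Siegel disks or be infinitely renormalizable.
As an application, we get conformal matings of such polynomials (Corollary \ref{C:mate}).

Tuning of quadratic polynomials is due to Douady and Hubbard \cite{DH85}.
Products of Mandelbrot sets among cubic polynomials were found by Epstein and Yampolsky \cite{EY}.
For polynomials, the Main Theorem is due to Inou and Kiwi \cite{IK}, and Shen and Wang \cite{SW}
allow several critical points in a cycle.
These works use external rays and puzzles, which a rational function need not have.
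For rational functions, Rees \cite{R} studied critically finite tunings in degree two.
McMullen \cite{Mu} and Gauthier \cite{G} showed that {\em some} copies of $M$ and of
its powers exist near suitable bifurcation parameters.
For a {\em given} $R$, the closest earlier result is that of Dudko and Luo \cite{DL}.
They assume only that $R$ has $2d-2$ superattracting cycles and a carpet Julia set, and they prove that
$\chi$ maps the closure of the hyperbolic component onto the product of the closed main cardioids.
(Boundedness of this component for $d=2$ is due to Epstein \cite{E}.)
Corollary \ref{C:carpet} passes from the cardioids to the entire Mandelbrot sets.
Some hypothesis is needed for this, see Remark \ref{R:ex}.
We do not decide which tunings exist in the exceptional case, and we do not treat
non-primitive cycles or cycles with several critical points.

The proof rests on an a priori bound.
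The use of wide arcs between small Julia sets, and the fact that such arcs disappear after boundedly
many pullbacks, come from Kahn \cite{K}; see also \cite{DL}, where unpublished work of Kahn on carpet components is mentioned.
We add two steps.
An average over small hyperbolic circles turns the bound into an inequality for the lifts of a single path.
This inequality is then proved by counting pairs of visits of the path to small Julia sets.

\section{Tunings}
\label{s:tun}

From now on, $I$ is primitive, its periods are at least three, and $n=|P|$.
We write $f^k$ for iterates.
Unless stated otherwise, constants depend only on $R$ and $I$.

Consider a rational function $f$ of degree $d$ and disjoint sets $K_x$, $x\in P$.
For $x\in Z$, the set $K_x$ is a point.
For $x\in I$, it is a non-degenerate continuum with connected complement.
We require that
\begin{enumerate}
\item[(T1)] $K_x$ is a component of $f^{-1}(K_{R(x)})$, mapped with degree $\deg_xR$.
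\end{enumerate}
These sets then contain all critical points of $f$.
Mark a point $y_x\in K_x$ as follows.
If $c\in I$ is critical of period $p$, then $y_c$ is the critical point in $K_c$, and
$y_{R^j(c)}=f^j(y_c)$ for $0\le j<p$.
Let $\sigma$ be a homeomorphism supported in small Jordan neighborhoods of the sets $K_c$ and
taking each $f^p(y_c)$ to $y_c$.
As in \cite{R,T}, we compare $\sigma\circ f$ with $R$.
We call $f$ a {\em tuning} of $R$ if, in addition to (T1),
\begin{enumerate}
\item[(T2)] $\sigma\circ f$ is Thurston equivalent to $R$ relative to the marked points, with $y_x$ corresponding to $x$.
\end{enumerate}
This does not depend on $\sigma$, since each of the neighborhoods contains one marked point.
The space $\Mc(R,I)$ consists of all marked tunings $(f,(y_x))$ up to M\"obius conjugacy.
We normalize them by fixing the positions of two critical points and of the image of one of them, which is taken in $I$.

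\begin{rem}
\label{R:stable}
Let marked functions $f_i\to f$ all satisfy (T1), and let every neighborhood of $K_x(f)$ contain
$K_x(f_i)$ for large $i$.
Then we can arrange that $\sigma_i\to\sigma$.
Hence, for large $i$, condition (T2) holds for $f_i$ if and only if it holds for $f$.
\end{rem}

Set $K=\bigcup_{x\in I}K_x$.
We keep the letter $Z$ for the set of points $y_x$, $x\in Z$, and set $X=\CP^1-K-Z$.
For $x\in I$, let $D_x\supset K_x$ be the open disk bounded by the closed geodesic of $X$ that surrounds $K_x$.
These disks are disjoint.
The annuli $D_x-K_x$ are called {\em funnels}.
Let $\ell(f)$ be the total hyperbolic length of the curves $\partial D_x$.

\begin{lem}
\label{L:ql}
If $c\in I$ is critical of period $p$, then $f^p$ has a quadratic-like restriction $D'\to D_c$
with filled Julia set $K_c$.
Its modulus is bounded below in terms of an upper bound for $\ell(f)$.
Moreover, $f^j(D')\subseteq D_{R^j(c)}$ for $0\le j\le p$.
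\end{lem}

\begin{proof}
Take the annular covers of $f^{-p}(X)$ and $X$ that correspond to the end $K_c$, and double them
along the ideal circle of this end.
In each double, the funnel is the one-sided $r_0$-neighborhood of the core geodesic, where $r_0=\log(1+\sqrt2)$.
By reflection, $f^p$ induces a two-sheeted covering between the doubles, and the inclusion $f^{-p}(X)\subset X$ induces
a holomorphic map $\iota$ that is a homeomorphism between the cores.
Thus $\iota$ halves the length of the core, and its hyperbolic derivative is at most $1/2$ at some point of the core.
By the Schwarz lemma and normality, this derivative is at most some $\theta<1$ on the whole funnel, where
$\theta$ depends only on a bound for $\ell(f)$.

Let $D'$ be the union of $K_c$ and its funnel in $f^{-p}(X)$.
Then $D'-K_c$ lies in the $\theta r_0$-neighborhood of the core, which gives the modulus.
Points of $D'-K_c$ escape, since $f^p$ multiplies their distance to the core by at least $1/\theta$.
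The last assertion follows from the Schwarz lemma applied in the same way to $f^{j-p}(X)\subseteq X$.
\end{proof}

Two quadratic-like restrictions of $f^p$ with the same critical point and connected Julia sets have the
same Julia set \cite[Theorem 5.11]{M}.
Hence the marked function determines the sets $K_x$, and $\chi$ is well defined.
It is continuous by \cite[Chapter II]{DH85}.
The function $R$ is itself a tuning, with $K_x=\overline U_x$ and $\chi(R)=0$.

We now define exceptional pairs, using the decomposition theory of \cite{P}.
A simple closed curve in $\CP^1-P$ is {\em essential} if it has at least two points of $P$ on each side.
A multicurve $\Gamma$ is a non-empty system of disjoint, pairwise non-isotopic essential curves.
It is {\em completely invariant} if the essential components of $R^{-1}(\Gamma)$
represent exactly the isotopy classes of $\Gamma$.
Components of $\CP^1-\Gamma$ are called {\em pieces}.
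For a piece $Y$, there is a unique component $Y_s$ of $\CP^1-R^{-s}(\Gamma)$ that becomes isotopic to $Y$
after filling in disks with at most one point of $P$.
The rule $Y\mapsto R(Y_1)$ is a self-map of the set of pieces.
A cycle of pieces of period $\mu$ is {\em polynomial} if one of its pieces $Y$ has a boundary curve over which
$Y_s$ has only one boundary curve, for all multiples $s$ of $\mu$.
The pair $(R,I)$ is {\em exceptional} if, for some completely invariant $\Gamma$, there are a piece $Y$ in a
non-polynomial cycle of period $\mu$ and a point $x\in I$ of period $\mu$ or $2\mu$ that lies in all $Y_s$.
Note that $\mu\ge2$ in this case.

The next proposition is not used in the proof of the Main Theorem, but helps to check its hypothesis.

\begin{prop}
Polynomials are not exceptional.
If $\Gamma$ makes $(R,I)$ exceptional, then $R$ maps some curve or piece of $\Gamma$ to itself, up to isotopy,
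with degree strictly between $1$ and $d$.
\end{prop}

\begin{proof}
Suppose that a curve or piece $B$ has connected preimages under all iterates.
If $Y\ne B$ is a piece, then every component of $R^{-s}(Y)$ has just one boundary curve over the side of $Y$ facing $B$.
Hence all cycles of period at least two are polynomial.
If $R$ is a polynomial, take for $B$ the piece containing $\infty$.

In general, a subdivision of the tree dual to $\Gamma$ embeds into the tree dual to $R^{-1}(\Gamma)$.
Thus $R$ induces a continuous self-map of the former tree.
A fixed point gives a curve or piece mapped to itself.
Degree one would produce a Levy cycle, formed by this curve or by boundary curves of this piece.
Degree $d$ would make all its iterated preimages connected.
\end{proof}

\begin{rem}
\label{R:ex}
The Main Theorem fails for period one.
The function $R(z)=-16z^2/(1-z)^4$ fixes the simple critical point $-1$, and $1\mapsto\infty\mapsto0\mapsto0$.
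Pulling back $\C-[0,\infty)$ and trimming near $0$, $1$, $\infty$ gives a quadratic-like restriction, so that $I=\{-1\}$ is primitive.
The topological tuning with $z^2-2$ replaces $\overline U_{-1}$ with a negative real segment.
A circle about $0$ crossing this segment has two preimages, both of degree two and isotopic to it.
This is a Thurston obstruction.
The example is a version of the missing tip of the Mandelbrot set in the family $z^2+\lambda/z^2$, cf.\ \cite{De}.
\end{rem}

\section{Straightening}

Everything depends on the following a priori bound, which is proved in Sections \ref{s:circ} and \ref{s:lift}.

\begin{thm}
\label{T:bound}
If $(R,I)$ is not exceptional, then $\ell$ is bounded on $\Mc(R,I)$.
\end{thm}

In this section we deduce the Main Theorem from it.
The arguments are adaptations of those in \cite{DH93,DH85,IK}.

\begin{prop}
\label{P:comp}
If $\ell$ is bounded on $\Mc(R,I)$, then $\Mc(R,I)$ is compact.
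\end{prop}

\begin{proof}
Set $B=\{y_x:x\in P\}$ and $B^+=B\cup f(B)$.
We first bound from below the lengths of closed geodesics in $\CP^1-B$.
We use \cite[Theorem 7.1]{DH93}: fix a small $L>0$, and add boundedly many punctures to a hyperbolic surface.
Then the inverse length of a simple closed geodesic equals, up to an error bounded in terms of $L$ and the number of punctures,
the sum of inverse lengths of those new geodesics in its old homotopy class that are shorter than $L$.

By the collar lemma, we can choose $L$ so that no geodesic of $\CP^1-B^+$ shorter than $L$ crosses a curve $\partial D_x$ essentially.
Each $D_x$ contains at most two points of $B^+$.
Hence such a geodesic can be moved off all $D_x$, and its lifts under $f$ and $\sigma\circ f$ agree.
Let $v$ be the vector of inverse lengths of all geodesics of $\CP^1-B$ shorter than $L$.
Applying the quoted theorem to $B\subseteq f^{-1}(B^+)$ and to $B\subseteq B^+$, we get $v\le Tv+O(1)$,
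where $T$ is the Thurston matrix of this system of curves for $\sigma\circ f$.
By (T2) and Thurston's theorem with marked points \cite{BCT}, the spectral radius of $T$ is less than one.
Only finitely many matrices can occur, so $v$ is bounded.

Therefore, the points of $B$ stay apart.
They include the critical values and the images of the three normalizing points.
Since a Hurwitz space is a finite covering of a configuration space, the functions $f$ form a precompact family in degree $d$.
Let tunings $f_i$ converge to a marked function $f$.
The diameter of $K_c(f_i)$ is bounded below, since this set contains both a critical point and a non-attracting fixed point of $f_i^p$.
By \cite[Theorem 5.8]{M}, quadratic-like maps with connected Julia sets and moduli bounded below form a compact set up to affine conjugacy.
Along a subsequence, the restrictions from Lemma \ref{L:ql} thus converge to quadratic-like restrictions of iterates of $f$ with connected Julia sets.
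By the last assertion of that lemma and the Hurwitz theorem, their domains and the intermediate images of these domains
are pairwise disjoint and miss $Z$.
Hence $f$ satisfies (T1).
Filled Julia sets are upper semicontinuous, so (T2) follows from Remark \ref{R:stable}.
\end{proof}

\begin{lem}
\label{L:match}
Let $g$ and $f$ be tunings of $R$, and $\phi$ an orientation-preserving conjugacy between them,
defined on $X(g)$ near $K(g)$ and respecting the labels $x$.
There exists a homeomorphism $h_0:X(g)\to X(f)$, equal to $\phi$ near $K(g)$ and conformal near $Z$, that has a lift $h_1$,
$f\circ h_1=h_0\circ g$, homotopic to $h_0$ in $X(f)$ relative to a neighborhood of $K(g)\cup Z$.
\end{lem}

\begin{proof}
Near $Z$, use B\"ottcher coordinates and their pullbacks to define $\phi$.
Condition (T2) provides an isotopy class of homeomorphisms that have a lift in the same class.
Choose $h_0$ in this class, equal to $\phi$ near all ends.
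Relative to the ends, $h_1$ differs from $h_0$ by twists through $s_x$ turns about the ends $x\in P$, where $s_x\deg_xR$ is an integer.
Twisting $h_0$ through $t_x$ turns replaces $s_x$ with
$$
s_x+t_{R(x)}/\deg_xR-t_x .
$$
All cycles in $P$ are critical, so these numbers vanish for a unique real vector $(t_x)$.
For $x\in Z$, any real $t_x$ is allowed, as it rotates a conformal coordinate.
On a cycle in $I$ with critical point $c$, we find $t_{R(c)}=2\sum s_x$, the sum being taken over the cycle.
This is an integer, and the other $t_x$ on the cycle differ from it by integers.
\end{proof}

\begin{prop}
\label{P:inj}
The map $\chi$ is injective.
\end{prop}

\begin{proof}
Suppose that $\chi(g)=\chi(f)$.
Spread the hybrid conjugacies along the cycles, and apply Lemma \ref{L:match}.
Then $h_0$ can be chosen quasiconformal on the sphere.
Its successive lifts $h_j$ have the same dilatation.
They stabilize on the iterated preimages of $K(g)$ and on the basin of $Z$, and are conformal almost everywhere there.

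Let $\Lambda$ be the rest of the sphere.
By Lemma \ref{L:ql}, every orbit in $\Lambda$ visits a fixed compact subset of $X(g)$ infinitely often.
The function $g$ expands the hyperbolic metric of $X(g)$, and does so uniformly on this subset.
Hence $\Lambda$ lies in the Julia set.
It has no interior, since its orbits avoid $K(g)$.
Therefore, $h_j$ converge to a quasiconformal conjugacy whose dilatation is supported on $\Lambda$.

If a rational function has an invariant line field on its Julia set, then it is a flexible Latt\`es map, or almost all
orbits in the Julia set converge to the postcritical set \cite[Theorem 3.17]{M}.
No orbit in $\Lambda$ converges to the postcritical set.
The function $g$ is not a Latt\`es map, since it has an attracting cycle or at least six postcritical points.
Thus the conjugacy is conformal.
\end{proof}

\begin{proof}[Proof of the Main Theorem assuming Theorem \ref{T:bound}]
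In view of Lemma \ref{L:ql} and Propositions \ref{P:comp} and \ref{P:inj}, only surjectivity remains.
Consider functions $f$ of degree $d$ with points $y_x$, where $x$ runs through $Z$ and the critical points in $I$.
Impose the $|Z|$ equations $f(y_x)=y_{R(x)}$, $x\in Z$, and the $2d-2$ equations that prescribe the critical points.
After normalization, we get an analytic set of dimension at least $m$ at every point.
Near a tuning $f$, it carries $m$ holomorphic families of quadratic-like maps.
By Remark \ref{R:stable}, nearby functions for which all $m$ Julia sets are connected are tunings.

Hybrid classes of quadratic-like maps are complex hypersurfaces \cite[Section 4]{L}.
Hence there is a non-constant holomorphic disk through $f$, on which any chosen $m-1$ coordinates of $\chi$ are constant.
By Proposition \ref{P:inj}, the remaining coordinate is not constant.
A non-constant straightening map of a one-parameter family is topologically holomorphic over $M$ \cite[Chapter IV]{DH85}.
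In particular, it is open at $f$.
Thus the image of $\chi$ meets every coordinate copy of $M$ in $M^m$ along a relatively open set.
The image is also compact and contains $0$.
Since $M$ is connected, the image is $M^m$.
\end{proof}

\section{Semiconjugacies and matings}

Let $\Omega$ be the union of all Fatou components of $R$ attracted to $I$.
These are Jordan domains with disjoint closures.

\begin{thm}
\label{T:semi}
Let $f$ be a tuning of $R$ with locally connected $K$.
There is a continuous map $\Phi:\CP^1-\Omega\to\CP^1$, holomorphic on the basin of $Z$, such that $f\circ\Phi=\Phi\circ R$.
The image of $\Phi$ is the complement to the interiors of all components of the sets $f^{-j}(K)$.
On the boundary of each component of $\Omega$, the map $\Phi$ is the Carath\'eodory loop of the corresponding component,
and $\Phi$ identifies no other points.
\end{thm}

\begin{proof}
We use the lifting argument of \cite{R,Sh,IS}; prime ends enter as in \cite{T}.
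Hybrid conjugacies and B\"ottcher coordinates of quadratic polynomials give a map $\phi$ as in Lemma \ref{L:match}, with $g=R$.
Let $h_j$ be the successive lifts of $h_0$.
They extend to homeomorphisms of prime end compactifications and, by local connectivity, to continuous maps of $\CP^1-\Omega$ to the sphere.

Add to $X(f)$ the prime ends of $K$, and remove a small forward invariant neighborhood of $Z$.
We obtain a compact surface $Y$, on which we fix a Riemannian metric.
We claim that the $f^j$-lifts of paths of length at most one have diameters tending to zero uniformly, in the sphere and hence in $Y$.
It suffices to check this for small disks and half-disks covering $Y$.
Away from $K$, this is the Shrinking Lemma \cite{LM}: univalent pullbacks of a disk not contained in a rotation domain shrink uniformly on compact subsets.
A half-disk at $K$ shrinks while it is lifted along $K$, by the proof of Lemma \ref{L:ql} and local connectivity.
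Once it is lifted to another component of $f^{-1}(K)$, it lies in a disk free of postcritical points, and the Shrinking Lemma applies again.

The tracks of the homotopy from $h_0$ to $h_1$ can be taken constant near $Z$ and lying in $Y$ elsewhere.
Their lifts form paths $\tau_j(z)$ from $h_0(z)$ to $h_j(z)$.
The path $\tau_{s+j}(z)$ is $\tau_s(z)$ followed by an $f^s$-lift of $\tau_j(R^s(z))$.
For large $s$, every $f^s$-lift of a path of length $t$ is homotopic to a path of length at most $(t+1)/2$.
Hence all $\tau_j(z)$ are homotopic to paths of bounded length.
By the claim, the distance from $h_s(z)$ to $h_{s+j}(z)$ tends to zero as $s\to\infty$, uniformly in $j$ and $z$.
Set $\Phi=\lim h_j$.
The sequence stabilizes on the basin of $Z$ and on the boundary of each component of $\Omega$, and $\Phi$ has the stated form there.

The same estimate holds for the maps $h_j^{-1}$.
This shows that $\Phi$ has the stated image.
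It also shows that $z=\lim h_s^{-1}(w_s)$, where $w_s$ is the limit of $h_j(z)$, along a common subsequence,
in the prime end compactification of $f^{-s}(X)$.
If the orbit of $\Phi(z)$ misses $K$, then $w_s=\Phi(z)$, so that $\Phi(z)$ determines $z$.
Otherwise, $w_s$ is the same prime end for all large $s$, and $z$ is the corresponding boundary point of a component of $\Omega$.
\end{proof}

Recall that $f$ is a {\em conformal mating} of two monic polynomials with locally connected, connected Julia sets
if there is a semiconjugacy from the disjoint union of their filled Julia sets onto $(\CP^1,f)$,
holomorphic in the interior, whose fibers are the ray equivalence classes.

\begin{cor}
\label{C:mate}
Let $(R,I)$ be as in the Main Theorem, and let $R$ be a conformal mating of hyperbolic critically finite polynomials $P_1$ and $P_2$.
Tune the cycles of $P_1$ and $P_2$ that correspond to $I$ with any quadratic polynomials whose Julia sets are connected and locally connected.
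Then the resulting polynomials $Q_1$ and $Q_2$ have a conformal mating.
\end{cor}

\begin{proof}
Let $f$ be the tuning of $R$ with the same quadratic polynomials, and $\psi_i$ the semiconjugacy from $P_i$ to $R$.
The maps $\psi_i$ take the closures of the tuned Fatou components and of their preimages homeomorphically onto the closures of the components of $\Omega$.
Thus the tuned cycles of $P_i$ are primitive.
Theorem \ref{T:semi} gives maps $\Phi_i$ for $(P_i,Q_i)$ and $\Phi$ for $(R,f)$.
Being conformal on the basin of infinity, $\Phi_i$ preserves external angles once $Q_i$ is suitably normalized.
The identifications made by $\Phi$ are exactly the $\psi_i$-images of those made by the maps $\Phi_i$.
Hence $\Phi\circ\psi_i\circ\Phi_i^{-1}$ are well-defined semiconjugacies, and their common fibers are the ray classes of $(Q_1,Q_2)$.
On the small Julia sets and their preimages, they agree with the hybrid conjugacies and their lifts.
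Extend them to the interiors by the same maps.
The extensions are continuous, since the diameters of the preimages tend to zero.
\end{proof}

\section{Averaging over circles}
\label{s:circ}

We now begin the proof of Theorem \ref{T:bound}.
Fix a tuning $f$.
A {\em gap} is a path with endpoints in $K$ and interior in $X$.
It is {\em trivial} if its interior is properly homotopic in $X$ into a funnel, and {\em essential} otherwise.
By the {\em class} of a gap we mean this proper homotopy class, without orientation.
For a path $\gamma$ in $\CP^1-Z$, let $N(\gamma)$ be the number of its subpaths that are essential gaps.
This number is finite by uniform continuity.

The modulus $\Mod\Fc$ of a family of paths is the infimal area of a conformal metric, in which all these paths have length at least one.
Let $W$ be the modulus of the family of all essential gaps.
The following is a form of the thin-thick decomposition used in \cite{K}.

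\begin{lem}
\label{L:thin}
There is a set $\Ac$ of at most $3n$ essential classes, represented by disjoint simple arcs,
such that the essential gaps of all other classes form a family of modulus at most $C$.
Moreover, $\ell(f)\le C(W+1)$.
Here $C$ depends only on $n$.
\end{lem}

\begin{proof}
The funnels lift to disjoint half-planes in the universal cover of $X$.
Choose a small absolute $\eps>0$ such that no disk of radius $10\eps$ meets three of them.
Call a boundary point $y$ of a half-plane {\em thin} if another half-plane is at distance less than $\eps$.
The perpendiculars of length $\eps/2$ drawn into the convex core of $X$ from the points that are not thin are disjoint.
The core has area less than $2\pi n$, so these points have total length at most $C$.

For thin $y$, let $y'$ be its image under the reflection that interchanges the two half-planes.
Extend the segment $[y,y']$ by the rays perpendicular to the boundaries of the half-planes.
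Any two arcs obtained in this way are disjoint or equal.
Their projections to $X$ fill disjoint bands, one for each class that occurs.
Let $\Ac$ be the set of these classes.

Equip the core with the hyperbolic metric, and extend it conformally so that each funnel is a flat cylinder of height $\pi/2$.
The bands are uniformly bi-Lipschitz equivalent to rectangles of height $\pi$ and total width at least $(\ell(f)-C)/2$.
This gives the bound on $\ell(f)$.
The complement of the bands has bounded area, hence so does its $1$-neighborhood.
An essential gap has length at least $\pi$.
If its class is not in $\Ac$, it meets this complement, and thus has length at least one in the $1$-neighborhood.
\end{proof}

Apply the same lemma also to the complement of $\bigcup_{x\in I'}K_x$, where $I'$ is the union of any two cycles in $I$.
Its arcs define a planar graph $G(I')$ with vertex set $I'$.
Call a path {\em irregular} if it contains a subpath of one of the following two kinds:
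\begin{itemize}
\item an essential gap whose class is not in $\Ac$;
\item a path from $K_x$ to $K_y$ that meets no other $K_z$, $z\in I'$, where $x\ne y$ are non-adjacent vertices of some $G(I')$.
\end{itemize}
These subpaths form a family $\Fc_0$ of bounded modulus, and each of them contains an essential gap.
A {\em lift of order $s$} is a lift under $f^s$.
A path is {\em $k$-regular} if it avoids $Z$ and the critical values of $f^k$, and none of its lifts of orders $0,\dots,k$ is irregular.
We write $\sum_s$ for the sum over all $d^s$ lifts $\gamma'$ of order $s$ of a path $\gamma$.
Theorem \ref{T:bound} will be reduced to

\begin{thm}
\label{T:lift}
If $(R,I)$ is not exceptional, then there are constants $C$ and $\theta<1$, independent of $f$ and $k$, such that
$$
\sum\nolimits_k N(\gamma')^2\le C\theta^kN(\gamma)^2
$$
for every $k$-regular path $\gamma$.
\end{thm}

Fix $k\ge n$.
Let $A$ be the union of $Z$ and the first $k$ images of the critical points of $f$.
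For $0\le j\le k$, equip $S_j=\CP^1-f^{-j}(A)$ with its hyperbolic metric and area element $dA$.
We write $C_k$ for constants that may depend on $k$ but not on $f$.
For example, $\area(S_j)\le C_k$.
Note that every $K_x$ contains a puncture of $S_j$.

A unit tangent vector $u$ to $S_j$ and a number $r\in(0,1]$ define a {\em circle}, namely,
the path $t\mapsto\exp(re^{it}u)$, $0\le t\le2\pi$.
Its length is $2\pi\sinh r\le 8r$.
On the space of circles, consider the measure $\nu_j=du\,dr/r^3$, where $du$ is the Liouville measure that projects to $dA$.
Since $du$ is invariant under rotations and the geodesic flow, we have, for fixed $r$ and any Borel function $\rho\ge0$,
$$
\int\Big(\int_\gamma\rho\,ds\Big)du\le 8r\int\rho\,dA.\eqno(1)
$$
For $z\in S_j$, let $\delta(z)$ be the infimal radius of a disk in the universal cover that is centered over $z$ and contains a lift of an essential gap.
Thus $\delta\le t$ along any path of length $t$ that contains an essential gap.
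Set
$$
W_j=\int_{S_j}\max(1,\delta^{-2})\,dA .
$$

\begin{lem}
\label{L:circ}
We have $W\le W_j<\infty$ and
$$
W_j-\area(S_j)\le 2\nu_j\{N\ge1\}.\eqno(2)
$$
If every path of a family $\Fc$ contains an essential gap, then
$$
\nu_j\{\gamma:\gamma\text{ has a subpath in }\Fc\}\le 64\,(W_j\Mod\Fc)^{1/2}.\eqno(3)
$$
Finally, for $0<a<1$,
$$
\int N^{1+a}\,d\nu_j\le\frac{64}{1-a}\,W_j.\eqno(4)
$$
\end{lem}

\begin{proof}
Essential gaps in $S_j$ have length at least one in the metric $\max(1,\delta^{-1})\,ds$.
Paths through the punctures form a family of modulus zero.
Hence $W\le W_j$.

Let $\tilde K$ be the preimage of $K$ in the universal cover of $S_j$.
Its components are unbounded.
Otherwise, it would have a compact relatively open subset, whose projection would give a
non-empty open and closed subset of some $K_x$ missing a puncture.
Let $P'$ consist of $Z$ and one puncture in each $K_x$, $x\in I$.
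Lift the inclusion $S_j\subseteq\CP^1-P'$ to the universal covers.
Each point of $\tilde K$ then lands in a component of the preimage of some $D_x-P'$, which we call the {\em cusp} of this point.
The cusp is locally constant on $\tilde K$.
The inclusion of $X$ into $\CP^1-P'$ is a homotopy equivalence, so a gap is essential exactly when the ends of its lift have different cusps.
It follows that the continuous function $\delta$ is positive, and that $\delta\ge1$ near the punctures.
Thus $W_j<\infty$.

If $\delta(z)<r\le1$, then two components of $\tilde K$ with different cusps meet the disk of radius $r$ over $z$.
Being unbounded, they meet its boundary, and the corresponding circle has $N\ge1$.
Integration over $r$ and $z$ gives (2).

Let $\rho\,ds$ be a metric, in which the paths of $\Fc$ have length at least one.
On a circle with a subpath in $\Fc$, we have $\delta\le8r$.
By (1), the left-hand side of (3) is at most
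$$
8\int\rho\int_{\delta/8}^\infty\frac{dr}{r^2}\,dA=64\int\frac\rho\delta\,dA .
$$
Now (3) follows from the Cauchy--Schwarz inequality.

Let $t_1,\dots,t_N$ be the lengths of the essential gaps of a circle $\gamma$.
Their sum is at most $8r$, and $\delta\le t_i$ on the $i$-th gap.
By convexity,
$$
N^{1+a}\le(8r)^a\sum t_i^{-a}\le(8r)^a\int_{\gamma\cap\{\delta\le8r\}}\delta^{-1-a}\,ds .
$$
By (1), the integral of the right-hand side is at most
$$
8^{1+a}\int\delta^{-1-a}\int_{\delta/8}^\infty r^{a-2}\,dr\,dA=\frac{64}{1-a}\int\delta^{-2}\,dA .
$$
This proves (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:bound} assuming Theorem \ref{T:lift}]
Apply (3) to the family of all essential gaps, and combine it with (2).
We obtain
$$
W_j\le128^2\,W+C_k.\eqno(5)
$$
The coefficient of $W$ here does not depend on $k$.

The covering $f^j:S_j\to S_0$ is a local isometry.
Hence circles in $S_j$ are the lifts of circles in $S_0$, and $\nu_j$ is the pullback of $\nu_0$.
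By (3) for the family $\Fc_0$ and by (5), the circles in $S_0$ that are not $k$-regular have measure at most $C_k\sqrt{W+1}$.
For a $k$-regular circle $\gamma$, the number of lifts of order $k$ with $N\ge1$ is at most
$$
\min\big(d^k,\,C\theta^kN(\gamma)^2\big)\le C\theta_1^kN(\gamma)^{2-2\eps},\qquad\theta_1=d^\eps\theta^{1-\eps}.
$$
Fix $\eps\in(0,1/2)$ so that $\theta_1<1$.
Use (2) on $S_k$, and then (4) and (5) on $S_0$:
$$
W\le2\nu_k\{N\ge1\}+C_k\le C'\theta_1^k\,W+C_k\sqrt{W+1},
$$
where $C'$ is independent of $k$ and $f$.
Choose $k$ so that $C'\theta_1^k\le1/2$.
Since $W$ is finite, it is bounded independently of $f$.
By Lemma \ref{L:thin}, so is $\ell(f)$.
\end{proof}

\section{Counting pairs of visits}
\label{s:lift}

It remains to prove Theorem \ref{T:lift}.
The support of $\sigma$ can be taken arbitrarily close to $K$.
Hence, by (T2), collapsing the components of $f^{-s}(K)$ to points identifies $f^s$ with $R^s$ up to homotopy relative to $P$.
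We use this to regard classes of gaps as classes of arcs in $\CP^1-P$ with ends in $I$, and their $f^s$-lifts as $R^s$-lifts.

Let $\gamma$ be a path that meets $K$.
Its essential gaps divide the set of times that it spends in $K$ into $N(\gamma)+1$ groups, called {\em visits}.
A visit lies in a single set $K_x$, and $x$ is its {\em label}.
Trivial gaps lift to trivial gaps of $f^{-s}(X)$.
Therefore, in a lift $\gamma'$ of order $s$, each visit of $\gamma$ is lifted to a single component of $f^{-s}(K)$.
The visit {\em survives} in $\gamma'$ if this component is in $K$.
Every visit of $\gamma'$ is a union of surviving visits of $\gamma$.
Every essential gap of $\gamma'$ joins two consecutive surviving visits, so that $N(\gamma')\le N(\gamma)$.
Note that subpaths of $k$-regular paths are $k$-regular.

\begin{lem}
\label{L:half}
If $\gamma$ is $s$-regular, and $\gamma'$ is a lift of order $s$, then $N(\gamma')\le2^{-\lfloor s/3n\rfloor}N(\gamma)$.
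\end{lem}

\begin{proof}
First, no arc has essential lifts, with ends in $I$, of arbitrarily high order.
Indeed, its class is represented by an internal ray of some $U_x$, a compact path $\beta$ in $\CP^1-P$, and an internal ray of some $U_y$.
By hyperbolicity, the lifts of $\beta$ of high order are short.
Since $I$ is primitive, the whole lift then lies in a Jordan neighborhood of a single set $\overline U_z$, and is trivial.
In particular, no essential class is its own iterated lift.

It suffices to treat $s=3n$, and to show that every essential gap of $\gamma'$ projects over at least two essential gaps of $\gamma$.
If it projects onto a single one, then all its intermediate images are essential gaps as well.
We get $3n+1$ classes in $\Ac$, each a lift of the next.
Two of them coincide, a contradiction.
\end{proof}

Call two visits {\em independent} if their labels are different points of the same cycle.
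A path is {\em sparse} if it has no independent visits.
Thus a sparse path has at most one label in each cycle, and its lifts are sparse.
The next lemma is the only place where we use that $(R,I)$ is not exceptional.

\begin{lem}
\label{L:sparse}
If $\gamma$ is sparse and $s$-regular, then $\sum_sN(\gamma')\le C(s+1)^mN(\gamma)$.
\end{lem}

\begin{proof}
Call a lift {\em complete} if it has as many labels as $\gamma$.
We will show that the sum of $N$ over the complete lifts of any given order is at most $CN(\gamma)$.
The lemma then follows by induction on the number of labels, if we group the other lifts by the first order at which they lose a label.
Boundedly many initial lifting steps affect only the constant, so we are free to skip them.

Suppose that two labels $x$, $y$ of $\gamma$ have periods $p$, $q$ such that $p/\gcd(p,q)\ge3$ and $q/\gcd(p,q)\ge3$.
The pairs $(R^t(x),R^t(y))$ then include the edges of a complete bipartite graph $K_{3,3}$.
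One of these pairs is not an edge of the planar graph $G(I')$.
By regularity, there are no complete lifts of order $pq$ or higher.

Otherwise, let $p$ be the least period of a label.
It divides twice the period of every label.
Set $g=p$ if $p$ is odd, and $g=p/2$ if $p$ is even.
Then $g\ge2$, and $g$ divides the periods of all labels.
For each label $x$, give the point $R^t(x)$ the color $t\bmod g$.

{\em An invariant graph.}
Let $\Bc_0\subseteq\Ac$ consist of the arcs whose ends have the same color.
Let $\Bc_{j+1}\subseteq\Bc_0$ consist of the arcs homotopic to concatenations of $R$-lifts of arcs from $\Bc_j$, with no points of $P$ in the interior.
These sets decrease, and so are equal to the same set $\Bc$ for $j\ge3n$.
The essential gaps of a lift of order $j$ have classes in $\Bc_j$.
Hence we may assume that the essential gaps of $\gamma$ are edges of the graph $G$ with vertex set $I$ and edge set $\Bc$.
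We may also assume that $N(\gamma)\ge1$.
Then these edges and all labels of $\gamma$ lie in one component $H$ of $G$.

Every edge of $G$ is homotopic into $R^{-j}(G)$, for all $j$.
Since $R$ permutes $I$, it permutes the components of $G$.
Let $H=H_0,\dots,H_{\mu-1}$ be the orbit of $H$.
Each $H_i$ has an edge.
The period $\mu$ is a multiple of $g$ and divides $p$.
Thus $\mu\ge2$, and $p$ equals $\mu$ or $2\mu$.

{\em An invariant multicurve.}
Let $\Gamma_0$ be the boundary of a thin neighborhood of $H_0\cup\dots\cup H_{\mu-1}$.
Its curves are homotopic into an arbitrarily thin neighborhood of $R^{-j}(G)$, so they have zero intersection numbers with $R^{-j}(\Gamma_0)$.
Pulling back, we see that the essential components of all $R^{-j}(\Gamma_0)$ have pairwise zero intersection numbers.
They therefore represent finitely many classes.
The classes that occur for infinitely many $j$ form a completely invariant system $\Gamma$.
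For the same reason, $\Gamma$ can be drawn disjoint from $G$.

Let $j$ be a large multiple of $\mu$, and $i\ne i'$.
Some component of $R^{-j}(\Gamma_0)$ separates the homotopic copies of $H_i$ and $H_{i'}$ in $R^{-j}(G)$.
It has an essential arc on each side, so it is essential and belongs to $\Gamma$.
Hence $\Gamma$ is non-empty, and the graphs $H_i$ lie in different pieces.
Let $Y$ be the piece containing $H$.
For any $j$, the copy of $H$ in $R^{-j}(G)$ contains an essential arc, and thus lies in $Y_j$.
It follows that $Y$ has period $\mu$, and that the vertices of $H$ lie in all $Y_j$.
Since $(R,I)$ is not exceptional, the cycle of $Y$ is polynomial.
After fewer than $\mu$ further lifts, we may assume that $Y$ itself has a boundary curve $\beta$ as in the definition of a polynomial cycle.

{\em The count.}
Join each vertex of $H$ to $\beta$ by a simple arc in $Y$ that avoids the other points of $P$ and crosses each edge of $H$ at most once.
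These {\em legs} play the role of the vertical arcs of \cite{K}.
Let $x\in I$ be such that $R^s(x)\in H$.
The component of $R^{-s}(Y)$ containing $x$ has a single boundary curve over $\beta$, and lies in a disk bounded by this curve.
The lifts of the leg of $R^s(x)$ that start at $x$ cut the disk into sectors.
Each sector contains one lift of each half-edge at $R^s(x)$.
Call a sector {\em occupied} if it contains a point of $P-\{x\}$.
Mark an edge of $R^{-s}(H)$ if, for some $x$, it leaves $x$ in an occupied sector or crosses a side of an occupied sector.
At most $12n^3$ edges are marked.

An essential arc that starts at $x$ and runs in $R^{-s}(H)$ contains a marked edge.
Otherwise, it stays in a union of consecutive unoccupied sectors, and is trivial.
Let $e_1,\dots,e_N$ be the edges of $H$ that represent the essential gaps of $\gamma$.
Each essential gap of a lift of $\gamma$ is represented by a concatenation of lifts of consecutive edges $e_i$.
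For fixed $i$, different lifts of $\gamma$ give different lifts of $e_i$.
Therefore, $\sum_sN(\gamma')\le12n^3N(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lift}]
By Lemmas \ref{L:half} and \ref{L:sparse}, there is $L_1$ such that
$$
\Big(\sum\nolimits_{L_1}N(\gamma')^2\Big)^{1/2}\le\tfrac14N(\gamma)\eqno(6)
$$
for all sparse $L_1$-regular paths.
Set $\eta=d^{-L_1/2}/4$, and choose $L_2\ge L_1$ so that $2^{\lfloor L_2/3n\rfloor}>2/\eta$.

Let $E(\gamma)$ be the number of unordered pairs of independent visits of $\gamma$.
Clearly, $E(\gamma)\le N(\gamma)^2$.
A visit survives in exactly one lift of order one, unless its label is a critical value.
Each cycle has only one critical value.
Hence two independent visits survive together in at most one lift of order one, and they remain independent there.
By induction, this holds for every order.
It follows that
$$
\sum\nolimits_sE(\gamma')\le E(\gamma)-\Delta_s,\eqno(7)
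$$
where $\Delta_s$ is the number of independent pairs that survive together in no lift of order $s$.

Let $\gamma$ be $L_2$-regular, with $N=N(\gamma)\ge1$.
Follow $\gamma$ until the first visit $b$ that is independent of an earlier visit.
Delete the essential gap just before $b$, and repeat the procedure starting from $b$.
Let $r$ be the number of deleted gaps.
What remains of $\gamma$ consists of sparse paths.
We have also found $r$ subpaths, no two of which share an essential gap, each joining two independent visits.

{\em Case 1: $r<\eta N$.}
An essential gap of a lift of $\gamma$ either lies over one of the sparse paths or passes over a deleted gap.
By (6) and the Minkowski inequality,
$$
\Big(\sum\nolimits_{L_1}N(\gamma')^2\Big)^{1/2}\le\tfrac14N+d^{L_1/2}r\le\tfrac12N .
$$

{\em Case 2: $r\ge\eta N$.}
At least $\eta N/2$ of the $r$ subpaths have at most $2/\eta$ essential gaps.
By Lemma \ref{L:half}, their lifts of order $L_2$ have no essential gaps.
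Hence the end visits $a$ and $b$ of such a subpath survive in disjoint sets of lifts of $\gamma$ of order $L_2$.
Record these two sets and the labels of $a$ and $b$.
The number of possible records is bounded.
Thus, for a constant $\kappa>0$, at least $\kappa N$ of the subpaths have the same record.
Let $a_i$ and $b_i$ be their end visits.
The visits $a_i$ are distinct, and so are the visits $b_i$.
{\em Every} pair $(a_i,b_j)$ is independent and survives together in no lift.
Therefore, $\Delta_{L_2}\ge\kappa^2N^2$.

Set $\lambda=d^{L_2}/\kappa^2$ and $F=N^2+\lambda E$.
In Case 1, inequality (7) gives $\sum_{L_1}F(\gamma')\le F(\gamma)-\frac34N^2$.
In Case 2, it gives
$$
\sum\nolimits_{L_2}F(\gamma')\le d^{L_2}N^2+\lambda\big(E(\gamma)-\kappa^2N^2\big)=F(\gamma)-N^2 .
$$
Since $F\le(1+\lambda)N^2$, there is a constant $\theta_0<1$ such that, in both cases,
$\sum_sF(\gamma')\le\theta_0F(\gamma)$ for some $s$ with $1\le s\le L_2$.
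This also holds if $N=0$.
Lifts of order $s$ of a $k$-regular path are $(k-s)$-regular.
By induction on $k$, starting with the trivial range $k<L_2$, we obtain
$$
\sum\nolimits_kN(\gamma')^2\le d^{L_2}\,\theta_0^{\,k/L_2-1}F(\gamma)\le d^{L_2}(1+\lambda)\,\theta_0^{\,k/L_2-1}N(\gamma)^2
$$
for every $k$-regular path $\gamma$.
This proves Theorem \ref{T:lift}, and with it Theorem \ref{T:bound} and the Main Theorem.
\end{proof}

\end{document}
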